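\documentclass[twocolumn,aps,prl]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{A Rigorous Bound on the Critical Exponent $\nu$\\
of a Homogeneous Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homogeneous Bose gas with a repulsive contact interaction and a lattice
cutoff is studied at finite temperature without any truncation. For every
coupling and temperature at which the gas has a transition, we prove that the
effective chemical potential vanishes and the correlation length diverges as
the density rises to its critical value. In three dimensions the exponent of
this divergence satisfies $\nu\geq 2/3$. The bound lies less than one per cent
below the accepted numerical value.
\end{abstract}

\maketitle

The superfluid transition can now be examined in atomic gases held in box
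traps~\cite{box} and optical lattices~\cite{paquiez}, as well as in liquid
helium~\cite{lipa}. Its critical behaviour was studied with the
renormalization group by Bijlsma and Stoof~\cite{henk}. Andersen and
Strickland~\cite{as} followed the flow of the full effective potential at
leading order in the derivative expansion. They found numerically that the
effective chemical potential and quartic coupling vanish at the transition, and
they estimated $\nu=0.73$. Later work on the classical $O(2)$ model has given
$\nu\simeq0.6717$, from the fourth order of the derivative
expansion~\cite{depolsi}, the conformal bootstrap~\cite{chester} and Monte
Carlo simulations~\cite{hasenbusch}. These determinations are numerical, and
they apply to the Bose gas through the hypothesis of universality.

Much less has been proved. For the Bose gas there are upper bounds on the
critical temperature~\cite{su,nam}. Condensation is established for hard-core
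lattice bosons~\cite{dls}, and a proof for dilute hard spheres has recently been
announced~\cite{openai}. These works do not address critical exponents. For
classical ferromagnets of Ising type one has the mean-field bounds
$\gamma\geq1$ and $\nu\geq1/2$~\cite{gj,review}, whose extension to general
Landau--Ginzburg--Wilson theories is a current conjecture~\cite{pv}. For such
ferromagnets Sokal~\cite{sokal} also proved Josephson's inequality
$d\nu\geq2-\alpha$~\cite{josephson}. The stronger bound $\nu\geq2/d$ is
familiar from systems with quenched disorder~\cite{ccfs}.

In this letter we show that the clean Bose gas obeys
\begin{equation}
\xi\sim(\rho_c-\rho)^{-\nu}\quad\Longrightarrow\quad\nu\geq\frac{2}{d},
\label{main}
\end{equation}
where $\xi$ is the correlation length and $\rho$ is the density. The precise
results, Eqs.~(\ref{vanish}), (\ref{jos}), (\ref{twothirds}) and
(\ref{integral}), assume neither power laws nor universality, and they hold at
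any strength of the repulsion. The same bound follows for the law
$\xi\sim|T-T_c(\rho)|^{-\nu}$ along the critical line. To our knowledge this is
the first proof that the interacting Bose gas in $d=3$ cannot have the
mean-field exponent $\nu=1/2$.

The closest earlier work is Ref.~\cite{sokal}. From it and from
Ref.~\cite{josephson} we take the idea of bounding the derivative of the
two-point function by the Schwarz inequality. That exponents measured against a
density can differ from those measured against its conjugate field is Fisher
renormalization~\cite{fisher}. The classical proofs do not carry over to bosons,
whose correlations need not increase with the chemical potential and for which
spatial reflection positivity is unavailable at general filling. We use instead
a quantum version of the Lebowitz inequality, a lower bound on the
compressibility, and an argument that needs no monotonicity.

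We consider the theory of Ref.~\cite{as},
\begin{equation}
{\cal L}_E=\psi^{\dagger}\partial_{\tau}\psi+\nabla\psi^{\dagger}\cdot\nabla\psi
-\mu\psi^{\dagger}\psi+g(\psi^{\dagger}\psi)^2,
\end{equation}
in units where $2m=1$. It requires an ultraviolet cutoff, for which we take a
periodic cubic lattice with unit spacing and $V=L^d$ sites. This gives the
Bose--Hubbard Hamiltonian
\begin{equation}
H=\sum_x\left[\psi_x^{\dagger}(-\Delta\psi)_x
+g\,\psi_x^{\dagger2}\psi_x^2\right],\qquad 0<g\leq\infty,
\label{H}
\end{equation}
where $\Delta$ is the nearest-neighbour Laplacian. We fix $\beta=1/T$, write
$u=\beta\mu$, and take averages with the weight $e^{-\beta H+uN}/Z$, where $N$
is the particle number. The hard-core gas $g=\infty$ is defined as a limit at
fixed $L$. Our finite-volume inequalities relate expectation values and pass to
this limit, so we derive them for $g<\infty$.

The one-body density matrix, the density and the occupation of the zero mode are
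\begin{equation}
\begin{gathered}
G_L(x)=\av{\psi_x^{\dagger}\psi_0},\\
\rho_L=G_L(0),\qquad \chi_L=\sum_xG_L(x).
\end{gathered}
\end{equation}
In the occupation number basis the off-diagonal elements of $H$ are nonpositive,
so all elements of $e^{-\beta H}$ are nonnegative. Hence
$0\leq G_L(x)\leq\rho_L$, the upper bound being the Schwarz inequality. The
momentum distribution $n_p=\sum_xe^{ipx}G_L(x)$ therefore obeys
$0\leq n_p\leq\chi_L$.

We define the effective chemical potential by writing $\chi_L$ as a Bose factor:
\begin{equation}
r_L\equiv-\beta\mu_{\rm eff}=\ln(1+1/\chi_L).
\end{equation}
For $g<\infty$ it vanishes together with the curvature of the effective
potential at the origin, which is the quantity used in Ref.~\cite{as}. Indeed,
that curvature is the inverse of the static susceptibility $\chi_{\rm st}$, and
inserting $1\leq y\coth y\leq1+y^2/3$ in the spectral representation gives
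$0\leq\chi_L+\frac12-T\chi_{\rm st}\leq\beta(4g\rho_L-\mu)/12$.

Our starting point is that repulsion can only lower the four-point function from
its Gaussian value. For any four sites, with $G_{ij}=G_L(x_i-x_j)$,
\begin{equation}
\av{\psi_1^{\dagger}\psi_2^{\dagger}\psi_3\psi_4}
\leq G_{13}G_{24}+G_{14}G_{23}.
\label{leb}
\end{equation}
To prove this we adapt the method of duplicate variables~\cite{lebowitz}. Take
two independent copies $\psi,\psi'$ of the gas, and define canonical boson
operators $a,b$ at each site by
\begin{equation}
\psi=\frac{a+ib}{\sqrt2},\qquad\psi'=\frac{a-ib}{\sqrt2}.
\end{equation}
The total kinetic energy and particle number keep their form. The interaction
becomes
\begin{align}
\psi^{\dagger2}\psi^2+\psi'^{\dagger2}\psi'^2
={}&\tfrac12\left(a^{\dagger2}a^2+b^{\dagger2}b^2\right)
+2a^{\dagger}a\,b^{\dagger}b\nonumber\\
&-\tfrac12\left(a^{\dagger2}b^2+b^{\dagger2}a^2\right).
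\end{align}
In the occupation number basis of $a$ and $b$ the first line is diagonal. The
second has nonpositive elements, which is the purpose of the factor $i$. The
Gibbs operator of the doubled system thus has nonnegative elements in each
finite-dimensional sector of fixed particle number. So does
$a_1^{\dagger}a_2^{\dagger}b_3b_4$, and its average is therefore nonnegative.
Since each copy conserves its own particle number, this average equals
\begin{align}
&-\tfrac14\av{(\psi_1^{\dagger}+\psi_1'^{\dagger})
(\psi_2^{\dagger}+\psi_2'^{\dagger})(\psi_3-\psi_3')(\psi_4-\psi_4')}
\nonumber\\
&\quad=\tfrac12\left[G_{13}G_{24}+G_{14}G_{23}
-\av{\psi_1^{\dagger}\psi_2^{\dagger}\psi_3\psi_4}\right].
\end{align}
This proves Eq.~(\ref{leb}).

In place of a truncated flow equation we shall use three exact differential
inequalities. The derivative of an average with respect to $u$ is its covariance
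with $N$. We have
$\psi_x^{\dagger}\psi_0N=\psi_x^{\dagger}\psi_0
+\sum_z\psi_x^{\dagger}\psi_z^{\dagger}\psi_z\psi_0$, so Eq.~(\ref{leb}) gives
the first inequality,
\begin{equation}
\partial_uG_L(x)\leq G_L(x)+\sum_zG_L(x-z)G_L(z).
\label{d1}
\end{equation}

For the second, let $B=-B$ be a set of $|B|$ sites, let $f$ be its indicator
function, and put $A=\sum_{x,y}f(x-y)\psi_x^{\dagger}\psi_y$. This operator is
Hermitian and commutes with $N$. We normal order $A^2$ and apply
Eq.~(\ref{leb}) to each term, which is allowed because $f\geq0$. One pairing
cancels $\av{A}^2$, and we are left with
\begin{equation}
\Var A\leq\sum_p\hat f(p)^2n_p(n_p+1)\leq V|B|\,\chi_L(\chi_L+1).
\end{equation}
The last step uses Parseval's identity. Now $\av{A}=V\sum_{x\in B}G_L(x)$ and
$\Var N=V\partial_u\rho_L$. The Schwarz inequality for the covariance of $A$ and
$N$ yields
\begin{equation}
\Big|\partial_u\sum_{x\in B}G_L(x)\Big|
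\leq\sqrt{|B|\,\chi_L(\chi_L+1)\,\partial_u\rho_L}.
\label{d2}
\end{equation}

The third inequality bounds the compressibility from below, in the spirit of
Ginibre's result for classical fluids~\cite{ginibre}:
\begin{equation}
\partial_u\rho_L\geq v(u)\,e^{-4d\beta\rho_L}.
\label{d3}
\end{equation}
Here $v(u)$ is the variance of an integer $n\geq0$ with weights
\begin{equation}
\exp\left[(u-2d\beta)n-\beta gn(n-1)\right],
\label{site}
\end{equation}
where $n\leq1$ if $g=\infty$. It is positive and continuous in $u$.

To prove Eq.~(\ref{d3}), expand $Z$ in the hopping terms. The result is a sum
over world-line configurations with nonnegative weights, in which $N$ has its
physical distribution. Call a site frozen if no hop starts or ends there. Given
the set of frozen sites and the configuration elsewhere, the occupations of the
frozen sites are independent and have the weights~(\ref{site}). A variance is at
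least the mean of the conditional variance, so $\Var N\geq v(u)VP$, where $P$ is
the probability that the origin is frozen. Let
$K_0=\sum_{|y|=1}(\psi_0^{\dagger}\psi_y+\psi_y^{\dagger}\psi_0)$. The
Hamiltonian $H+K_0$ has no hopping at the origin, and the Peierls--Bogoliubov
inequality gives
\begin{equation}
P=\frac{Z[H+K_0]}{Z[H]}\geq e^{-\beta\av{K_0}}\geq e^{-4d\beta\rho_L},
\end{equation}
which proves Eq.~(\ref{d3}).

The density in Eq.~(\ref{d3}) is bounded uniformly in $L$. The function $\ln Z$
is convex in $u$ and nonnegative, and the kinetic energy is nonnegative, so
\begin{equation}
\rho_L(u)\leq\frac{\ln Z(u+1)}{V}
\leq\ln\sum_ne^{(u+1)n-\beta gn(n-1)}.
\label{rhomax}
\end{equation}

We next take the thermodynamic limit and locate the critical point. Summing
Eq.~(\ref{d1}) over $x$ gives $\partial_u\chi_L\leq\chi_L(\chi_L+1)$. As
$u\to-\infty$ at fixed $L$, the function $e^{-u}G_L$ tends to the heat kernel
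$e^{\beta\Delta}$, so $r_L+u\to0$. It follows that
\begin{equation}
\partial_ur_L\geq-1,\qquad r_L\geq-u.
\label{slope}
\end{equation}
The functions $r_L+u$ are thus nondecreasing. By Helly's theorem, every sequence
$L\to\infty$ has a subsequence along which $r_L(u)$ converges to some
$r(u)\in[0,\infty]$ for all $u$. We fix any such subsequence and define
\begin{equation}
u_c=\beta\mu_c=\sup\Big\{u:\ \inf_{u'\leq u}r(u')>0\Big\}\geq0.
\label{uc}
\end{equation}
This is the end of the normal phase, the first point at which the occupation of
the zero mode ceases to be bounded.

\emph{Our only hypothesis is that there is a transition, meaning that
$u_c<\infty$.} It holds whenever the gas is condensed at some chemical
potential. For $g=\infty$, $d\geq3$ and low temperature it is a theorem. At
$\mu=2d$ the gas is then the spin-$\frac12$ $xy$ model in zero field, for which
Dyson, Lieb and Simon proved $\liminf\chi_L/V>0$ along even $L$~\cite{dls}. In
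that case all our conclusions are unconditional.

Fix $u_1\in(-1,u_c)$ and choose $\delta>0$ such that $r\geq3\delta$ for
$u\leq u_1$. For large $L$ we have $r_L\geq2\delta$ on a finite grid of mesh
$\delta$ in $[-1,u_1]$ that starts at $-1$. By Eq.~(\ref{slope}),
$r_L\geq\delta$ on this whole interval, and $\chi_L\leq(e^{-u}-1)^{-1}$ for
$u\leq-1$. Both $\sup_{u\leq u_1}\chi_L$ and $\int_{-\infty}^{u_1}\chi_L\,du$
are therefore bounded uniformly in large $L$.

Let $M_L=\sum_x|x|^4G_L(x)$, where $|x|$ is the Euclidean distance on the torus.
Since $|x|^4\leq8|x-z|^4+8|z|^4$, Eq.~(\ref{d1}) gives
$\partial_uM_L\leq(1+16\chi_L)M_L$. Hence
\begin{equation}
M_L(u)\leq M_0\exp\Big[u+16\int_{-\infty}^u\chi_L\,du'\Big],
\label{moment}
\end{equation}
where $M_0$ is the fourth moment of the heat kernel on $\mathbb{Z}^d$. In
addition, integrating Eq.~(\ref{d2}) with $B=\{x,-x\}$ and using the Schwarz
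inequality shows that $G_L(x)$ is H\"older continuous in $u\leq u_1$, with
exponent $1/2$ and a constant independent of $L$.

By the Arzel\`a--Ascoli theorem and a diagonal argument, along a further
subsequence each $G_L(x)$ converges to a limit $G(x)$, locally uniformly in
$u<u_c$. By Eq.~(\ref{moment}), the sum and the second moment of $G_L$ converge
in the same way. We obtain the finite and continuous functions
\begin{equation}
\begin{gathered}
\rho=G(0),\qquad\chi=\sum_xG(x),\\
\xi^2=\frac{1}{2d\chi}\sum_x|x|^2G(x).
\end{gathered}
\end{equation}
Thus $\xi$ is the second-moment correlation length, for which
$n_p\simeq\chi/(1+p^2\xi^2)$ at small $p$. What follows holds for every limit
obtained in this way, so its uniqueness is not needed.

Put $u_0=u_c-1$. By Eqs.~(\ref{d3}) and (\ref{rhomax}) there is a constant
$\kappa>0$, independent of $L$, such that $\partial_u\rho_L\geq\kappa$ on
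$[u_0,u_c]$. On $[u_0,u_c)$ the density therefore increases strictly, from a
value $\rho_0$ to a finite limit $\rho_c$, and it can serve as the control
parameter. Moreover,
\begin{equation}
t\equiv\rho_c-\rho\geq\kappa\,(u_c-u).
\label{tu}
\end{equation}

Our first result is that \emph{the effective chemical potential vanishes and the
correlation length diverges at the critical point}:
\begin{equation}
0<-\mu_{\rm eff}\leq\mu_c-\mu,\qquad\lim_{\mu\uparrow\mu_c}\xi=\infty.
\label{vanish}
\end{equation}
Suppose that $r(u)\geq u_c-u+2\epsilon$ for some $u<u_c$ and $\epsilon>0$. Then
Eq.~(\ref{slope}) gives $r\geq\epsilon$ on $[u,u_c+\epsilon]$, contrary to the
definition~(\ref{uc}). This proves the first part. Since $e^y-1\leq2y$ for
$0\leq y\leq1$, it implies
\begin{equation}
\chi\geq\frac{1}{2(u_c-u)}\geq\frac{\kappa}{2t},\qquad u_0\leq u<u_c.
\label{chi}
\end{equation}
In particular the exponent in $\chi\sim t^{-\gamma}$ satisfies $\gamma\geq1$.

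Now let $B(u)$ be the set of sites with $|x|^2\leq8d\xi^2$, and let
$\Omega=|B(u)|$ be the correlation volume. Chebyshev's inequality gives
\begin{equation}
\sum_{x\in B(u)}G(x)\geq\tfrac34\chi.
\label{cheb}
\end{equation}
The left side is at most $\rho_c\Omega$. Hence $\Omega$ and $\xi$ diverge with
$\chi$, which completes the proof of Eq.~(\ref{vanish}). It also follows that
$\Omega/\xi^d\to\omega_d(8d)^{d/2}$, where $\omega_d$ is the volume of the unit
ball.

Our second result is \emph{a hyperscaling inequality whose constant depends only
on the dimension}:
\begin{equation}
\limsup_{\mu\uparrow\mu_c}\ \beta(\mu_c-\mu)(\rho_c-\rho)\,\xi^d\geq c_d,
\label{jos}
\end{equation}
where $c_d=[64\,\omega_d(8d)^{d/2}]^{-1}$. The idea is that each doubling of
$\chi$ requires a relative entropy of order one per correlation volume.

For large integers $k$, let $u_k$ be the smallest $u$ at which $\chi=2^k$. A
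subscript $k$ will denote values at this point. The $u_k$ increase to $u_c$, and
$\chi\leq2^k$ for $u\leq u_k$. Keep the set $B=B(u_k)$ fixed. The sum of $G$
over $B$ is at most $\frac12 2^k$ at $u_{k-1}$, and by Eq.~(\ref{cheb}) it is at
least $\frac34 2^k$ at $u_k$. We integrate Eq.~(\ref{d2}) between these points,
apply the Schwarz inequality to $\int du\sqrt{\partial_u\rho_L}$, and let
$L\to\infty$. After squaring we find
\begin{equation}
\Omega_k\,(u_k-u_{k-1})(\rho_k-\rho_{k-1})\geq\frac{1}{16(1+2^{-k})}.
\label{double}
\end{equation}

Write $s=(u_c-u)(\rho_c-\rho)$. The left side of Eq.~(\ref{double}) is at most
$\Omega_ks_{k-1}$, so it remains to compare $s_{k-1}$ with $s_k$. The sequence
$s_k$ decreases, but Eqs.~(\ref{tu}) and (\ref{chi}) limit its rate of decrease:
\begin{equation}
s_k\geq\kappa(u_c-u_k)^2\geq\kappa\,4^{-k-1}.
\end{equation}
For any $K>4$, the number of indices $k\leq n$ with $s_{k-1}>Ks_k$ is
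consequently at most $n\ln4/\ln K+O(1)$. For all other large $k$,
\begin{equation}
\Omega_ks_k\geq\frac{1}{16K(1+2^{-k})}.
\label{good}
\end{equation}
There are infinitely many such $k$. Letting $k\to\infty$ and then $K\downarrow4$
proves Eq.~(\ref{jos}).

By Eq.~(\ref{tu}) we have $s\leq t^2/\kappa$, and we arrive at \emph{the bound
on the critical exponent}:
\begin{equation}
\limsup_{\rho\uparrow\rho_c}\ (\rho_c-\rho)^{2/d}\,\xi
\geq(c_d\kappa)^{1/d}>0.
\label{twothirds}
\end{equation}
If $\nu=\lim\ln\xi/\ln(1/t)$ exists, then $\nu\geq2/d$, which is
Eq.~(\ref{main}). Otherwise the bound holds for the upper limit. It is not
confined to exceptional densities. By Eq.~(\ref{good}),
$\xi_k\geq{\rm const}\times K^{-1/d}t_k^{-2/d}$ for an asymptotic fraction of at
least $1-\ln4/\ln K$ of the indices $k$, and $K$ may be taken as large as we
please.

There is also a bound that holds at every density near $\rho_c$. We integrate
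Eq.~(\ref{d2}) from $u_0$ to $u$ with the fixed set $B=B(u)$, now using
$\sqrt{\partial_u\rho_L}\leq\partial_u\rho_L/\sqrt{\kappa}$. The resulting
integral over $d\rho_L$ converges as $L\to\infty$, because the integrand
converges uniformly to a continuous function and the $\rho_L$ are monotone and
convergent. On this range $\chi+1\leq3\chi$ by Eq.~(\ref{chi}). With
Eq.~(\ref{cheb}) we obtain
\begin{equation}
\tfrac34\chi(\rho)-\chi(\rho_0)\leq\sqrt{\frac{3\Omega}{\kappa}}\;X,\qquad
X=\int_{\rho_0}^{\rho}\chi\,d\rho'.
\end{equation}
Near $\rho_c$ the left side exceeds $\chi/2$. Hence there is a constant $c>0$
such that, for all small $t$,
\begin{equation}
\xi^{d/2}\geq c\,\frac{\chi}{X}=c\,\frac{\partial\ln X}{\partial\rho}.
\label{point}
\end{equation}
If $\chi$ lies between two positive multiples of $t^{-\gamma}$ with $\gamma>1$,
this gives $\xi\geq{\rm const}\times t^{-2/d}$ for all small $t$. With no such
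assumption, Eq.~(\ref{chi}) shows that $X\to\infty$, and therefore
\begin{equation}
\int_{\rho_1}^{\rho_c}\xi^{d/2}\,d\rho=\infty
\qquad\text{for every }\rho_1\in[\rho_0,\rho_c).
\label{integral}
\end{equation}

Equation~(\ref{integral}) allows us to pass from the density to the temperature
without knowing that the critical line is smooth. Let $I$ be a bounded interval
of temperatures at each of which there is a transition. \emph{Suppose that there
are a measurable function $T_c(\rho)$ and a number $\nu\geq0$ such that, for each
$T\in I$,}
\begin{equation}
\xi(T,\rho)\leq C_T\,|T-T_c(\rho)|^{-\nu}
\label{temp}
\end{equation}
\emph{for all $\rho$ just below $\rho_c(T)$, with $C_T<\infty$. Then
$\nu\geq2/d$.} The assumption is met whenever the usual power law at fixed
density holds uniformly along a piece of the critical line.

To prove the claim, suppose that $\nu<2/d$. Then
$\int_I|T-T_c(\rho)|^{-d\nu/2}\,dT$ is bounded uniformly in $\rho$. By Tonelli's
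theorem, for almost every $T\in I$ the same integrand is integrable over every
bounded range of $\rho$. For such $T$, Eq.~(\ref{temp}) contradicts
Eq.~(\ref{integral}).

For $d=3$ our result is
\begin{equation}
\nu\geq\tfrac23=0.6666\ldots.
\end{equation}
Monte Carlo simulations of the $xy$ universality class give
$\nu=0.67172(2)$~\cite{hasenbusch}, the bootstrap gives
$0.67175(10)$~\cite{chester}, and the specific heat of $^4$He gives
$0.6709(1)$~\cite{lipa}. If the gas belongs to this class, no lower bound can
exceed ours by more than $0.8\%$. For $d=4$ the bound equals the expected exact
value $1/2$.

The choice of variable matters. Define $\nu_\mu$ by
$\xi\sim(\mu_c-\mu)^{-\nu_\mu}$, and let
$\rho_c-\rho\sim(\mu_c-\mu)^{1-\alpha_+}$, where $\alpha_+\geq0$ by
Eq.~(\ref{tu}). Then $\nu=\nu_\mu/(1-\alpha_+)$, and Eq.~(\ref{jos}) gives
Josephson's inequality $d\nu_\mu\geq2-\alpha_+$ for the quantum gas. Experiment
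and simulation find a negative specific heat exponent in $d=3$, so that
$\alpha_+=0$ and the two exponents coincide. We have not proved this. For
$\nu_\mu$ our result says that a value below $2/3$ would require the
compressibility to diverge as a power.

To summarize, we have proved that the normal phase of the repulsive Bose
gas~(\ref{H}) can end only at a point where the effective chemical potential
vanishes and the correlation length diverges, and that $\nu\geq2/3$ there in
three dimensions. This is an exact inequality for the quantum system, and it does
not refine the numerical value of $\nu$. Our arguments concern the approach from
the normal side. They do not establish that the condensate sets in continuously
or that the effective quartic coupling vanishes, and for finite $g$ we have
assumed that a transition occurs.

It would be interesting to extend the bound to continuum gases with a potential
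of finite range. Our proof of Eq.~(\ref{leb}) uses the on-site form of the
interaction, and the main task is to find a substitute for it that holds after
averaging over large distances.

\end{document}
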